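\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Sh{{\mathcal S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof\,:} }
\newcommand{\epf}{{\hfill$\Box$}\bigskip}

\begin{document}

\title{Reconnected geodesics and multiplicities in the length spectrum of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
On a hyperbolic surface the Selberg trace formula limits the number of closed geodesics that can share one length. The known substitutes for variable curvature require the curvature to be negative, and they save only an unspecified exponential factor. In this paper we show that the exponents given by the trace formula are valid for every smooth metric on a closed orientable surface of genus at least two. If $h$ is the volume entropy, then at most $Ce^{3hL/4}$ free homotopy classes have length $L$, and there are at least $ce^{hL/3}$ different lengths below $L$. The proof compares four closed geodesics which are related by reconnections at two crossings. The same idea shows that the set of periods of a Reeb flow in dimension three grows at a rate which is at least one third of the topological entropy. We do not determine the optimal exponents.
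\end{abstract}

\section{Introduction}

Trace formulae express the spectrum of a quantum system through the periods of its classical orbits, and orbits of equal period contribute to them coherently. It is therefore important to know how degenerate the set of periods can be. Let $S$ be a closed orientable surface of genus at least two with a smooth Riemannian metric. For $w\in\Gamma=\pi_1(S)$, $w\neq e$, let $\ell(w)$ be the length of a shortest closed geodesic in the free homotopy class $[w]$. We study the multiplicity and the number of different lengths,
\[ m(L)=\#\{[w]: \ell(w)=L\},\qquad N(L)=\#\big(\{\ell(w): w\neq e\}\cap[0,L]\big). \]
There are $e^{hL+o(L)}$ classes of length at most $L$, where $h>0$ is the volume entropy \cite{CK}. If the curvature is negative, then every closed geodesic is the shortest one in its class, and $h$ is the topological entropy of the geodesic flow \cite{Man}.

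For constant curvature $-1$ one has $h=1$, and $m$ is always unbounded \cite{Ra2}. On arithmetic surfaces $N(L)=O(e^{L/2})$, so that the mean multiplicity is at least of order $e^{L/2}/L$; see \cite{LuSa}. In the other direction, the Selberg trace formula yields
\begin{equation}\label{classical}
   m(L)\le Ce^{3L/4}\qquad\mbox{and}\qquad N(L)\ge e^{L/3-o(L)}.
\end{equation}
The first bound follows from the error term in the prime geodesic theorem \cite{Hu,Ra1}, and the second from the mean square estimate for this error term due to Cherubini and Guerreiro \cite{CG}.

Much less is known if the curvature varies. For negative curvature Pollicott and Sharp \cite{PS}, using Dolgopyat's estimates \cite{Do}, proved a prime geodesic theorem with an exponential error term. It implies $m(L)\le Ce^{(h-\eta)L}$ and $N(L)\ge ce^{\eta L}$ for some $\eta>0$, but $\eta$ depends on the metric and no positive lower bound for $\eta/h$ is provided. The fine structure of the length spectrum has been studied by Dolgopyat and Jakobson \cite{DJ} and by Schenck \cite{Sch}, whose results on variable curvature concern generic or dense sets of metrics. Exponential separation of the lengths also appears as a hypothesis in the recent rigidity theorem \cite{DDMO}. As far as we know, it has remained open whether (\ref{classical}), or any bounds which save a fixed fraction of $h$, hold for all negatively curved metrics.
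\medskip

We answer this question, and no assumption on the curvature is needed. For every smooth metric on $S$ and all large $L$ we prove
\begin{equation}\label{main}
   m(L)\le Ce^{3hL/4}\qquad\mbox{and}\qquad N(L)\ge c\,e^{hL/3};
\end{equation}
see theorems \ref{multthm} and \ref{distthm}. Both statements are stable at an exponentially small scale. If the curvature is at least $-\kappa^2$, then the first bound holds for all lengths in a window of width $ce^{-2\kappa L}$ taken together, and the lengths in the second bound can be chosen this far apart. Theorem \ref{typthm} shows that almost all classes have multiplicity at most $e^{2hL/3+o(L)}$. Finally, theorem \ref{reebthm} extends the exponent in the lower bound to arbitrary Reeb flows in dimension three. It is a version of Katok's theorem \cite{Ka} on the growth of periodic orbits in which each period is counted only once.

These results fall short of the optimal exponents, which we do not determine. The arithmetic examples show that neither $3/4$ nor $1/3$ can be moved past $1/2$, and for constant curvature we do not improve on the exponents in (\ref{classical}).
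\medskip

The proof uses no spectral theory. If two closed geodesics cross and are reconnected at the crossing, then the total length drops. This principle goes back to Morse \cite{Mo}; it underlies the work of Freedman, Hass and Scott \cite{FHS}, the positivity of Otal's cross ratio \cite{Ot}, and the smoothing conditions of Mart\'{\i}nez-Granado and Thurston \cite{MT}. In physics, reconnected orbits were introduced by Sieber and Richter \cite{SR}. Their action difference is a symplectic area \cite{Sp,TR}, which in dynamics is known as the temporal distance of a contact flow \cite{KB}. We cut closed geodesics into two pieces and consider
\[ \ell(ab)+\ell(a'b')-\ell(ab')-\ell(a'b). \]
Each of the two junctions contributes a term whose sign can be read off from the circle at infinity. If the signs agree, then the expression cannot vanish. The rest is counting, in the spirit of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}. To reach the exponent $3/4$ we attach to each geodesic the shortest piece that can be exchanged without changing the length. This step resembles the use of consecutive points in Sz\'ekely's proof \cite{Sz} of the Szemer\'edi--Trotter theorem.

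Section \ref{prel} recalls the facts on minimal geodesics and shadows that we need and sorts the elements of $\Gamma$ into ordered families. In section \ref{recon} we first estimate the length differences under reconnection. Then we count different lengths and multiplicities, and at the end we treat Reeb flows.

\section{Preliminaries}\label{prel}

Let $X$ be the universal cover of $S$, with the lifted distance $d$ and with $\Gamma$ acting by deck transformations. We fix $o\in X$ and write $|a|=d(o,ao)$, so that $|a^{-1}|=|a|$ and $\ell(a)=\min_x d(x,ax)\le|a|$. Let $D$ be the diameter of $S$, and let $\kappa>0$ be such that the curvature is at least $-\kappa^2$. The letters $c$ and $C$ denote positive constants which depend only on the surface and may change from line to line. A general reference for this section is \cite{BH}.

\subsection{Minimal geodesics}

A geodesic of $X$ is called {\em minimal} if it realizes the distance between any two of its points. We choose an auxiliary hyperbolic metric on $S$ and use it to identify $X$ with the Poincar\'e disc centered at $o$. The word `hyperbolic' will refer to this auxiliary metric, which is bi-Lipschitz equivalent to $d$. Distances on the circle $\partial X$ are angles at $o$. Every $u\in\Gamma\setminus\{e\}$ has an attracting fixed point $u^+$ and a repelling fixed point $u^-$ on $\partial X$.

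\begin{lemma}[\cite{Mo}, see also \cite{FHS}]\label{morse}
(a) Every minimal segment is at Hausdorff distance at most $C$ from the hyperbolic segment with the same endpoints.

\noindent
(b) Every $u\in\Gamma\setminus\{e\}$ has an axis, i.e., a minimal unit speed geodesic $\gamma:\R\to X$ such that $u\gamma(t)=\gamma(t+\ell(u))$ for all $t$.
\end{lemma}

\noindent
An axis runs from $u^-$ to $u^+$, and $|u^j|=j\ell(u)+O(1)$ as $j\to\infty$. The space $(X,d)$ is Gromov hyperbolic. Hence the Gromov product
\[ (x|y)_z=\tfrac12\big(d(z,x)+d(z,y)-d(x,y)\big) \]
differs by at most $C$ from the distance of $z$ to a minimal segment from $x$ to $y$. By (a) the same holds for the hyperbolic segment.

Two pairs of points on $\partial X$ are {\em linked} if the four points are distinct and each pair separates the other.

\begin{lemma}\label{meet}
Let $(\xi_1,\eta_1)$ and $(\xi_2,\eta_2)$ be linked. If $x_i,y_i\in X$ are sufficiently close to $\xi_i,\eta_i$ in the closed disc, then any two minimal segments from $x_1$ to $y_1$ and from $x_2$ to $y_2$ intersect.
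\end{lemma}
\pf By lemma \ref{morse}(a) the first segment avoids fixed neighborhoods of $\xi_2$ and $\eta_2$, and the second avoids fixed neighborhoods of $\xi_1$ and $\eta_1$. Prolong both segments radially from their endpoints to $\partial X$. The prolonged paths join linked pairs, so they meet. The four added pieces lie in small neighborhoods of four distinct points, and therefore none of them meets the other path. \epf

\begin{lemma}[\cite{Co}]\label{growth}
For $R\ge0$ we have $ce^{hR}\le\#\{a\in\Gamma:|a|\le R\}\le Ce^{hR}$.
\end{lemma}

\noindent
Consequently we can fix $c_0\ge 2D+1$ such that the shells
\[ \Sh_R=\{a\in\Gamma: R-c_0\le |a|\le R+c_0\} \]
satisfy $ce^{hR}\le\#\Sh_R\le Ce^{hR}$ for all $R\ge0$. They are invariant under inversion. Every class of length at most $L$ has a representative with $|w|\le L+2D$, so there are at most $Ce^{hL}$ such classes.

\subsection{Directions and shadows}

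For $a\neq e$ let $\theta(a)\in\partial X$ be the endpoint of the hyperbolic ray from $o$ through $ao$. Given $r>0$, the {\em shadow} $I(a)$ consists of the endpoints of all hyperbolic rays from $o$ which meet the closed hyperbolic ball of radius $r$ about $ao$. It is a closed arc centered at $\theta(a)$ or the whole circle. The following properties are standard; compare \cite{Su}.

\begin{lemma}\label{shadow}
There are $\eps\in\,]0,\frac1{10}]$ and $r,R_0,K>0$ such that for $a,b\in\Gamma\setminus\{e\}$:
\begin{itemize}
\item[(a)] If $|a|,|b|\ge R_0$ and $|ab|\ge|a|+|b|-3c_0$, then $\theta(a^{-1})$ and $\theta(b)$ are at distance at least $10\eps$.
\item[(b)] If $\xi\in\partial X$ is at distance at least $\eps$ from $\theta(a^{-1})$, then $a\xi\in I(a)$.
\item[(c)] If $|a|+|a^{-1}b|\le|b|+3c_0$, then $\theta(b)\in I(a)$.
\item[(d)] If $|a|\ge R_0$, then $I(a)$ has length at most $\eps$.
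\item[(e)] If $a\in\Sh_R$, then $I(a)\cap I(a')\neq\emptyset$ for at most $K$ elements $a'\in\Sh_R$.
\end{itemize}
\end{lemma}
\pf In (a) we have $(a^{-1}o|bo)_o\le 3c_0/2$. Thus the hyperbolic segment from $a^{-1}o$ to $bo$ passes within a bounded distance of $o$. If $R_0$ is large, it subtends an angle at $o$ which is bounded below, and this defines $\eps$.

In (b) the hyperbolic ray from $a^{-1}o$ to $\xi$ subtends an angle of at least $\eps$ at $o$. Hence it passes within a distance of $o$ that depends only on $\eps$. Applying $a$ gives (b) for large $r$. In (c) we have $(o|bo)_{ao}\le 3c_0/2$, so $ao$ is at a bounded distance from the hyperbolic segment from $o$ to $bo$. This gives (c) for large $r$. Now fix $r$ and increase $R_0$ to obtain (d).

If $I(a)$ meets $I(a')$, then $ao$ and $a'o$ are at a bounded distance from points $y$ and $y'$ on one hyperbolic ray from $o$. Say $y$ comes first. By lemma \ref{morse}(a),
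\[ d(y,y')\le d(o,y')-d(o,y)+C\le |a'|-|a|+C. \]
For $a,a'\in\Sh_R$ it follows that $|a^{-1}a'|\le C$, which proves (e). \epf

\subsection{Bundles}

\begin{definition}[Bundle]
A finite nonempty set $A\subset\Gamma$ is a bundle if $|a|\ge R_0$ for all $a\in A$, and if for all distinct $a,a'\in A$ and both signs the points $\theta(a^{\pm1})$ and $\theta(a'^{\pm1})$ are at distance at most $\eps$, whereas $I(a^{\pm1})\cap I(a'^{\pm1})=\emptyset$.
\end{definition}

\noindent
Let $U^\pm(A)$ be the shortest closed arc which contains all $I(a^{\pm1})$, $a\in A$. Its length is at most $3\eps$, and we order it counterclockwise. For distinct $a,a'\in A$ put $\sigma^\pm(a,a')=1$ if $I(a^{\pm1})$ precedes $I(a'^{\pm1})$, and $\sigma^\pm(a,a')=-1$ otherwise. The {\em type}
\[ \sigma(a,a')=\sigma^+(a,a')\,\sigma^-(a,a') \]
is symmetric in $a$ and $a'$. We call $A$ {\em monotone} if all its pairs have the same type. A bundle which is not monotone contains a {\em mixed triple}, by which we mean elements $a_1,a_2,a_3$ with $\sigma(a_1,a_2)\neq\sigma(a_1,a_3)$.

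\begin{lemma}\label{color}
Let $R_1\ge R_0+c_0$ be a fixed integer. For every $R\ge R_1$ the shell $\Sh_R$ is a disjoint union of at most $C$ bundles.
\end{lemma}
\pf Join $a,a'\in\Sh_R$ by an edge if $I(a)$ meets $I(a')$ or $I(a^{-1})$ meets $I(a'^{-1})$. By lemma \ref{shadow}(e) all degrees are at most $2K$, so $\Sh_R$ splits into $2K+1$ sets without edges. Divide $\partial X$ into arcs of length at most $\eps$, and split each set further according to the arcs which contain $\theta(a)$ and $\theta(a^{-1})$. \epf

\noindent
We fix these partitions and refer to their parts as {\em colors}. The next lemma says that a monotone bundle is thin.

\begin{lemma}\label{thin}
Let $B$ be a monotone bundle and $\rho\ge0$. There are at most $Ce^{h\rho}$ pairs $(b_1,b_2)\in\Sh_\rho\times\Sh_\rho$ such that
\[ \theta(b)\in I(b_1)\quad\mbox{and}\quad\theta(b^{-1})\in I(b_2^{-1})\quad\mbox{for some}\quad b\in B. \]
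If $B\subset\Sh_R$, then $\#B\le Ce^{hR/2}$.
\end{lemma}
\pf We may assume that $\rho$ and $R$ are large. Let $n=\#\Sh_\rho$. The endpoints of the shadows of the elements of $\Sh_\rho$ divide each of the arcs $U^\pm(B)$ into at most $4n+1$ cells, namely single points and the intervals between them. A cell meets at most $K$ of these shadows. Let $b$ run through $B$ in the order of $\theta(b)$. Then $\theta(b^{-1})$ moves monotonically as well, so at most $8n+2$ pairs of cells are visited. This gives at most $(8n+2)K^2$ pairs $(b_1,b_2)$.

If $b\in\Sh_R$, choose $b_1$ such that $b_1o$ is within $D$ of the midpoint of a minimal segment from $o$ to $bo$, and write $b=b_1b_2$. Then $b_1,b_2\in\Sh_{R/2}$. By lemma \ref{shadow}(c) this pair is one of those just counted, and it determines $b$. \epf

Two bundles $A$ and $B$ are {\em compatible} if there are $a\in A$ and $b\in B$ such that both the distance from $\theta(a^{-1})$ to $\theta(b)$ and the distance from $\theta(b^{-1})$ to $\theta(a)$ are at least $10\eps$. In this case
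\begin{equation}\label{apart}
   {\rm dist}(U^-(A),U^+(B))\ge4\eps\quad\mbox{and}\quad{\rm dist}(U^-(B),U^+(A))\ge4\eps.
\end{equation}

\begin{lemma}\label{fixed}
Let $A$ and $B$ be compatible, and let $u=u_1\cdots u_{2j}$ be a product whose factors are taken alternately from the two bundles. Then $u\neq e$, $u^+\in I(u_1)$, and $u^-\in I(u_{2j}^{-1})$.
\end{lemma}
\pf By (\ref{apart}) and lemma \ref{shadow}(b), for all $a\in A$ and $b\in B$,
\[ aU^+(B)\subset I(a)\subset U^+(A)\quad\mbox{and}\quad bU^+(A)\subset I(b)\subset U^+(B). \]
Hence $u$ maps all points at distance at least $\eps$ from $\theta(u_{2j}^{-1})$ into $I(u_1)$. In particular $u\neq e$ and $uI(u_1)\subset I(u_1)$. Iterating a point of $I(u_1)\setminus\{u^-\}$ shows that $u^+\in I(u_1)$. The same argument applies to $u^{-1}$. \epf

\section{Reconnection and the length spectrum}\label{recon}

\subsection{Length differences}

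We begin with a single reconnection. The first lemma joins two closed geodesics at a crossing, and the second one splits a closed geodesic into two.

\begin{lemma}[Joining]\label{join}
There is $c_1\in\,]0,1]$ with the following property. If $(u^-,u^+)$ and $(v^-,v^+)$ are linked, then
\[ \ell(uv)\le\ell(u)+\ell(v)-c_1e^{-\kappa(\ell(u)+\ell(v))}. \]
\end{lemma}
\pf Let $\gamma_u$ and $\gamma_v$ be axes. By lemma \ref{meet} we may assume that $\gamma_u(0)=\gamma_v(0)=p$. Let $\phi$ be the angle between their velocities at $p$, let $s=\min_{w\neq e}\ell(w)$, and put
\[ T=\tfrac12(\ell(u)+\ell(v)),\qquad \omega=\max_{|t|\le T}d(\gamma_u(t),\gamma_v(t)),\qquad q=\gamma_u(-T). \]
The point $vq$ is within $2\omega$ of $\gamma_u(-T+\ell(v))$, so $uvq$ is within $2\omega$ of $\gamma_u(T)$. The point $uq$ is within $\omega$ of $\gamma_v(-T+\ell(u))$, so $vuq$ is also within $2\omega$ of $\gamma_u(T)$. Since $u$ and $v$ have different fixed points, $uv\neq vu$, and therefore $4\omega\ge s$.

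By Toponogov's hinge theorem \cite{CE}, two minimal segments of length $t$ which leave $p$ at an angle $\psi$ end at a distance $d'$ with
\[ \sinh(\kappa d'/2)\le\sinh(\kappa t)\sin(\psi/2). \]
For $\psi=\phi$ this yields $\omega\le C\phi e^{\kappa T}$, and hence $\phi\ge ce^{-\kappa T}$. For $\psi=\pi-\phi$ and $t=s$ it yields $d(\gamma_u(-s),\gamma_v(s))\le2s-c\phi^2$. Thus
\[ \ell(uv)\le d(u^{-1}p,vp)=d\big(\gamma_u(-\ell(u)),\gamma_v(\ell(v))\big)\le\ell(u)+\ell(v)-c\phi^2, \]
and the claim follows. \epf

\begin{lemma}[Splitting]\label{split}
If $(v^-,(uv)^+)$ and $(u^-,(vu)^+)$ are linked, then
\[ \ell(uv)\ge\ell(u)+\ell(v). \]
\end{lemma}
\pf Let $\gamma$ be an axis of $uv$ and let $\beta(x)=\lim_{t\to\infty}(d(x,\gamma(t))-t)$ be its Busemann function. Then $\beta(uvx)=\beta(x)-\ell(uv)$. As $t\to\infty$ we have $\gamma(t)\to(uv)^+$ and $u^{-1}\gamma(t)\to(vu)^+$. By lemma \ref{meet}, for all $j\ge j_0$ and all large $t$, a minimal segment from $v^{-j}o$ to $\gamma(t)$ meets a minimal segment from $u^{-j}o$ to $u^{-1}\gamma(t)$. The triangle inequality at a common point gives
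\[ d(v^{-j}o,\gamma(t))+d(u^{-j}o,u^{-1}\gamma(t))\ge d(u^{-j}o,\gamma(t))+d(v^{-j}o,u^{-1}\gamma(t)). \]
Subtract $2t$ and let $t\to\infty$. Since $\beta(uv^{-j}o)=\beta(v^{-j-1}o)-\ell(uv)$, we obtain
\begin{equation}\label{tele}
   \ell(uv)\ge\big[\beta(u^{-j}o)-\beta(u^{-j+1}o)\big]+\big[\beta(v^{-j-1}o)-\beta(v^{-j}o)\big].
\end{equation}
The Gromov products $(u^{-j}o|\gamma(t))_o$ are bounded for $j,t\ge0$, because $u^-\neq(uv)^+$. Hence $\beta(u^{-j}o)=j\ell(u)+O(1)$, and likewise $\beta(v^{-j}o)=j\ell(v)+O(1)$. Now average (\ref{tele}) over $j_0\le j\le n$ and let $n\to\infty$. \epf

The two reconnections can be carried out one after the other.

\begin{theorem}[Four geodesics]\label{four}
Let $A$ and $B$ be compatible bundles, and let $a\neq a'$ in $A$ and $b\neq b'$ in $B$ satisfy $\sigma(a,a')=\sigma(b,b')$. If the four lengths below are at most $L$, then
\begin{equation}\label{foureq}
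   |\ell(ab)+\ell(a'b')-\ell(ab')-\ell(a'b)|\ge c_1e^{-2\kappa L}.
\end{equation}
\end{theorem}
\pf Exchanging $b$ and $b'$ reverses both $\sigma^+(b,b')$ and $\sigma^-(b,b')$ and does not affect (\ref{foureq}). So we may assume that
\begin{equation}\label{signs}
   \sigma^+(a,a')=\sigma^-(b,b')\quad\mbox{and}\quad\sigma^-(a,a')=\sigma^+(b,b').
\end{equation}
Note that if $\xi\neq\xi'$ lie in one arc and $\eta\neq\eta'$ in a disjoint arc, then $(\eta,\xi)$ and $(\eta',\xi')$ are linked exactly when $\xi,\xi'$ and $\eta,\eta'$ occur in the same counterclockwise order.

By lemma \ref{fixed} the repelling and attracting points of $ab$ lie in $I(b^{-1})$ and $I(a)$, and those of $a'b'$ lie in $I(b'^{-1})$ and $I(a')$. By (\ref{apart}) and the first relation in (\ref{signs}) these pairs are linked. Lemma \ref{join} gives
\[ \ell(aba'b')\le\ell(ab)+\ell(a'b')-c_1e^{-2\kappa L}. \]
Next put $u=ba'$ and $v=b'a$, so that $uv$ is conjugate to $aba'b'$. By lemma \ref{fixed},
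\[ v^-\in I(a^{-1}),\quad (uv)^+\in I(b),\quad u^-\in I(a'^{-1}),\quad (vu)^+\in I(b'). \]
By (\ref{apart}) and the second relation in (\ref{signs}), lemma \ref{split} applies and gives
\[ \ell(aba'b')\ge\ell(u)+\ell(v)=\ell(a'b)+\ell(ab'). \]
The two inequalities imply (\ref{foureq}). \epf

From now on we write
\[ \delta(L)=\tfrac13\,c_1e^{-2\kappa L}, \]
and an {\em $L$-window} is a subinterval of $[0,L]$ of length at most $\delta(L)$.

\begin{corollary}\label{three}
Let $A$ and $B$ be compatible bundles, let $a_1,a_2,a_3\in A$ be a mixed triple, and let $J_1,J_2,J_3$ be $L$-windows. Then at most one $b\in B$ satisfies $\ell(a_ib)\in J_i$ for $i=1,2,3$.
\end{corollary}
\pf Suppose that $b\neq b'$ both do. We have $\sigma(a_1,a_i)=\sigma(b,b')$ for $i=2$ or for $i=3$. For $a=a_1$ and $a'=a_i$ the left-hand side of (\ref{foureq}) is at most $2\delta(L)$, which contradicts theorem \ref{four}. \epf

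\subsection{The number of different lengths}

\begin{theorem}[Different lengths]\label{distthm}
For all large $L$ there are at least $ce^{hL/3}$ classes whose lengths are at most $L$ and differ pairwise by at least $\delta(L)$. In particular, $N(L)\ge ce^{hL/3}$.
\end{theorem}
\pf Let $\xi,\eta\in\partial X$. The pairs $(u^+,u^-)$ are dense in $\partial X\times\partial X$. Hence there are $u_1,u_2,u_3\in\Gamma$ such that $u_1^+,u_2^+,u_3^+$ are distinct points within $\eps/4$ of $\xi$, in this order, and $u_3^-,u_1^-,u_2^-$ are distinct points within $\eps/4$ of $\eta$, in this order. The shadows $I(u_i^{\pm j})$ shrink to $u_i^\pm$ as $j\to\infty$. For large $j$ the elements $a_i=u_i^j$ therefore form a bundle and a mixed triple. We carry out this construction four times, with $\xi$ and $\eta$ running independently through two antipodal points. Since $11\eps<\pi/2$, every bundle is compatible with one of the four triples. Let $M$ be the maximum of $|a_i|$ over these triples.

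Put $R=L-M-c_0$. By lemma \ref{color} there is a bundle $B\subset\Sh_R$ with $\#B\ge ce^{hL}$. Choose a compatible triple. Then $\ell(a_ib)\le|a_i|+|b|\le L$ for $b\in B$. Divide $[0,L]$ into consecutive half-open intervals of length $\delta(L)$, the last one possibly shorter, and let $n$ be the number of those which contain a length. Corollary \ref{three} shows that $\#B\le n^3$. It remains to pick one length from every second of these $n$ intervals. \epf

\subsection{Multiplicities}

We first describe how a closed geodesic is cut into pieces. Let $L>1$. For every class with length in $[L-1,L]$ fix a representative $w$ and an axis $\gamma$. Choose $x_t\in\Gamma$ for $t\in\R$ such that
\[ d\big(x_to,\gamma(t\,\ell(w)/L)\big)\le D\quad\mbox{and}\quad x_{t+L}=wx_t, \]
and define $w[s,t]=x_s^{-1}x_t$. Then $w[s,t]\,w[t,t']=w[s,t']$ and $w[s+L,t+L]=w[s,t]$, and $w[s,s+L]$ is conjugate to $w$. Since $\gamma$ is minimal and $c_0\ge2D+1$,
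\begin{equation}\label{piece}
   w[s,t]\in\Sh_{t-s}\quad\mbox{for}\quad0\le t-s\le L.
\end{equation}
For $R_1\le k\le L/2$ and $s\in\R$ we call
\[ (a,b)=(w[s,s+k],\,w[s+k,s+L])\in\Sh_k\times\Sh_{L-k} \]
a {\em cut of size $k$} of the class. Both $|ab|$ and $|ba|$ are at least $\ell(w)\ge|a|+|b|-3c_0$. By lemma \ref{shadow}(a), every bundle containing $a$ is compatible with every bundle containing $b$.

\begin{theorem}[Largest multiplicity]\label{multthm}
For every $L>0$ there are at most $Ce^{3hL/4}$ classes with length in $J=[L-\delta(L),L]$. In particular, $m(L)\le Ce^{3hL/4}$.
\end{theorem}
\pf We may assume that $L$ is large, and we consider only classes with length in $J$. Let $k$ be an integer with $R_1\le k\le L/4$. Call a class {\em $k$-flexible} if it has a cut $(a,b)$ of size $k$ for which there is $a'\in\Sh_k$ such that
\begin{equation}\label{flex}
   a'\neq a,\quad a'\mbox{ has the color of }a,\quad\mbox{and}\quad\ell(a'b)\in J.
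\end{equation}
Otherwise call it {\em $k$-rigid}. If $(a,b)$ is any cut of size $k$ of a $k$-rigid class, then $a$ is the only element of its color with $\ell(ab)\in J$. Thus $a$, and with it the class, is determined by $b$ and the color of $a$. It follows that there are at most $Ce^{h(L-k)}$ classes which are $k$-rigid. For $k=\lfloor L/4\rfloor$ this number is at most $Ce^{3hL/4}$.

Each remaining class is $k$-flexible for a smallest integer $k\in[R_1,L/4]$. Let ${\cal C}_k$ be the set of classes which belong to $k$ in this way. We shall prove that
\begin{equation}\label{Ck}
   \#{\cal C}_k\le Ce^{h(L/2+k)}.
\end{equation}
Summing over $k\le L/4$ then completes the proof.

For each class in ${\cal C}_k$ choose one cut $(a,b)$, made at a position $s$, and one $a'$ as in (\ref{flex}). Ther are at most $Ce^{2hk}$ possibilities for $a$, $a'$, and the color of $b$. Fix these data and let $B$ be the set of all $b$ which then occur. Each $b\in B$ determines its class $[ab]$. The bundles $\{a,a'\}$ and $B$ are compatible. For $b\neq b'$ in $B$ all four lengths in (\ref{foureq}) lie in $J$, so theorem \ref{four} forces $\sigma(b,b')=-\sigma(a,a')$. Hence $B$ is monotone.

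Put $\rho=(L-2k+1)/2$. For $b\in B$ we use the representative $w$ and the position $s$ of its class to write $b=b_1zb_2$, where
\begin{eqnarray*}
   b_1 & = & w[s+k,\,s+k+\rho]\in\Sh_\rho, \\
   z & = & w[s+k+\rho,\,s+L-\rho]\in\Sh_{k-1}, \\
   b_2 & = & w[s+L-\rho,\,s+L]\in\Sh_\rho.
\end{eqnarray*}
By (\ref{piece}) we have $|b_1|+|zb_2|\le|b|+3c_0$ and $|b_2|+|b_1z|\le|b|+3c_0$. Lemma \ref{shadow}(c) gives $\theta(b)\in I(b_1)$ and $\theta(b^{-1})\in I(b_2^{-1})$. By lemma \ref{thin}, at most $Ce^{h\rho}$ pairs $(b_1,b_2)$ occur.

For each such pair there are at most $C$ possibilities for $z$. If $k=R_1$, this holds because $\Sh_{k-1}$ has bounded size. If $k>R_1$, then the class is $(k-1)$-rigid by the minimality of $k$, and $(z,b_2ab_1)$ is one of its cuts of size $k-1$. So $z$ is determined by $b_2ab_1$ and its own color.

Therefore $\#B\le Ce^{h\rho}$, and $\#{\cal C}_k\le Ce^{h(2k+\rho)}$, which is (\ref{Ck}). \epf

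For most classes a smaller exponent is available.

\begin{theorem}[Typical multiplicity]\label{typthm}
Let $W$ be a union of $n\ge1$ $L$-windows. Then
\begin{equation}\label{typ}
   \#\{[w]:\ell(w)\in W\}\le Cn^{1/3}e^{8hL/9}.
\end{equation}
In particular, for every $\eta>0$,
\[ \#\big\{[w]:\ell(w)\le L,\ m(\ell(w))\ge e^{(2/3+\eta)hL}\big\}\le Ce^{(1-\eta/3)hL}. \]
\end{theorem}
\pf For $L'\le L$ an $L$-window intersects $[0,L']$ in an $L'$-window. By summing a geometric series it is thus enough to prove (\ref{typ}) for the classes with length in $[L-1,L]$. Define $k\le2L/9$ by $e^{9hk/2}=e^{hL}n^{-3}$. If $k<R_1$, then $n^3\ge ce^{hL}$ and the trivial bound $Ce^{hL}$ suffices.

Otherwise we choose a cut of size $k$ for each class. Fix colors $A\subset\Sh_k$ and $B\subset\Sh_{L-k}$ which occur together in a cut; they are compatible. We need to bound $\sum_{b\in B}\#A_b$, where
\[ A_b=\{a\in A:\ell(ab)\in W\}. \]
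If $A_b$ is monotone, then $\#A_b\le Ce^{hk/2}$ by lemma \ref{thin}. By corollary \ref{three}, there are at most $(\#A)^3n^3$ elements $b$ for which $A_b$ contains a mixed triple. Hence
\[ \sum_{b\in B}\#A_b\le Ce^{h(L-k/2)}+Ce^{4hk}n^3\le Cn^{1/3}e^{8hL/9}. \]
This proves (\ref{typ}). For the second assertion, note that at most $Ce^{(1/3-\eta)hL}$ lengths in $[0,L]$ have the stated multiplicity, and take these points as windows. \epf

\begin{remark}\rm
(a) Every length is an integer multiple of the length of a primitive class, and each primitive length has at most $CL$ multiples below $L$. So there are at least $ce^{hL/3}/L$ different lengths of primitive classes below $L$.

\smallskip\noindent
(b) Smoothness cannot be dropped. On a translation surface of genus at least two every $\ell(w)$ is a sum of lengths $l_i$ of saddle connections, and $\#\{i:l_i\le R\}\le CR^2$ by \cite{Mas}. For $0<t\le1$ this gives
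\[ N(L)\le e^{tL}\prod_i(1-e^{-tl_i})^{-1}\le e^{tL+C/t^2}. \]
Taking $t=L^{-1/3}$ yields $N(L)\le\exp(CL^{2/3})$, so both bounds in (\ref{main}) fail. The reason is that geodesics can branch at a cone point, and a reconnection there need not shorten them.
{\hfill$\diamondsuit$}
\end{remark}

\subsection{Reeb flows in dimension three}

The argument for theorem \ref{distthm} needs only two linear orders, and these can also be supplied by a horseshoe. Let $\alpha$ be a smooth contact form on a closed three-dimensional manifold, and let ${(\varphi_t)}_{t\in\R}$ be its Reeb flow. Denote by $P(L)\le\infty$ the number of different periods in $]0,L]$ of its closed orbits, iterates included.

A {\em horseshoe with $k$ branches and time bound $T$} consists of an embedded square $Q$ transverse to the flow, disjoint vertical strips $V_1,\ldots,V_k\subset Q$, disjoint horizontal strips $H_1,\ldots,H_k\subset Q$, and smooth functions $\tau_i:V_i\to\,]0,T]$. It is required that $F_i(x)=\varphi_{\tau_i(x)}(x)$ defines a diffeomorphism from $V_i$ onto $H_i$ which satisfies the Conley--Moser conditions \cite{Mos}, expanding horizontally and contracting vertically.

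We use Katok's horseshoe theorem \cite{Ka,KH} in its version for flows \cite{LY,LiSa}: {\em if a smooth flow without fixed points on a closed three-dimensional manifold has topological entropy $h_{\rm top}>h'>0$, then it has a horseshoe with $k\ge e^{h'T}$.} This result is often stated as an approximation of the entropy by compact hyperbolic sets. The branches $F_i$ then arise from separated orbit segments in such a set which start and end near one point; see the supplement of \cite{KH}.

\begin{theorem}[Different periods]\label{reebthm}
If the Reeb flow has topological entropy $h_{\rm top}>0$, then
\[ \liminf_{L\to\infty}\frac{\ln P(L)}{L}\ge\frac{h_{\rm top}}{3}. \]
In particular, this applies to the lengths of closed geodesics on any closed Riemannian surface whose geodesic flow has positive entropy.
\end{theorem}
\pf Fix $h'\in\,]0,h_{\rm top}[$ and a horseshoe with $k\ge e^{h'T}$, so that $k\ge2$. By transversality $d\alpha$ is an area form on $Q$. After reflecting a coordinate we may assume that it is positive.

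For a nonempty word $u=i_1\ldots i_n$ the map $F_u=F_{i_n}\circ\cdots\circ F_{i_1}$ sends a vertical strip $V_u$ onto a horizontal strip $H_u$, with return time $\tau_u\le nT$. We have $V_{uv}\subset V_u$ and $H_{uv}\subset H_v$, and different words of the same length have disjoint strips. The vertical curve ${\cal V}_u=\bigcap_jV_{u^j}$ and the horizontal curve ${\cal H}_u=\bigcap_jH_{u^j}$ meet at the fixed point $p_u$ of $F_u$. In this proof we write $\ell(u)=\tau_u(p_u)$. This is a period of the flow, and $\ell(uv)=\ell(vu)$.

Suppose that $V_u\cap V_v=H_u\cap H_v=\emptyset$. Put $\sigma^+(u,v)=1$ if $V_u$ is to the left of $V_v$, and $\sigma^-(u,v)=1$ if $H_u$ is below $H_v$; otherwise these signs are $-1$. Let $\sigma=\sigma^+\sigma^-$. We claim that
\begin{equation}\label{area}
   {\rm sign}\big(\ell(uv)-\ell(u)-\ell(v)\big)=\sigma(u,v).
\end{equation}
Denote by $q(u,v)$ the unique point of ${\cal H}_u\cap{\cal V}_v$. Consider the path in $V_u$ which runs along ${\cal H}_u$ from $p_u$ to $q(u,uv)$ and then along ${\cal V}_{uv}$ to $p_{uv}$. Its image under $F_u$ runs along ${\cal H}_u$ from $p_u$ to $q(u,vu)$ and then along ${\cal V}_{vu}$ to $p_{vu}$. Since $d\tau_u=F_u^*\alpha-\alpha$, the difference $\tau_u(p_{uv})-\ell(u)$ is the integral of $\alpha$ along
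\[ p_{uv}\to q(u,uv)\to q(u,vu)\to p_{vu}. \]
Add the same identity with $u$ and $v$ exchanged, and use $\ell(uv)=\tau_u(p_{uv})+\tau_v(p_{vu})$. It follows that $\ell(uv)-\ell(u)-\ell(v)$ is the integral of $\alpha$ along
\[ q(u,uv)\to q(u,vu)\to q(v,vu)\to q(v,uv)\to q(u,uv). \]
This is a simple closed curve, and it is positively oriented exactly if $\sigma(u,v)=1$. Stokes' theorem proves (\ref{area}).

Now let $a\neq a'$ be words of length $2$, and let $b\neq b'$ be words of length $n$. We apply (\ref{area}) to the pairs $(ab,a'b')$ and $(ba',b'a)$ and obtain
\begin{eqnarray*}
   {\rm sign}\big(\ell(aba'b')-\ell(ab)-\ell(a'b')\big) & = & \sigma^+(a,a')\,\sigma^-(b,b'), \\
   {\rm sign}\big(\ell(aba'b')-\ell(a'b)-\ell(ab')\big) & = & -\sigma^+(b,b')\,\sigma^-(a,a').
\end{eqnarray*}
If $\sigma(a,a')=\sigma(b,b')$, then these signs are opposite, and hence
\[ \ell(ab)+\ell(a'b')\neq\ell(ab')+\ell(a'b). \]
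Since $\sigma(11,22)=-\sigma(12,21)$, the words of length $2$ contain a mixed triple $a_1,a_2,a_3$. As in corollary \ref{three}, the map $b\mapsto(\ell(a_1b),\ell(a_2b),\ell(a_3b))$ is injective on the $k^n$ words of length $n$. Thus
\[ P((n+2)T)\ge k^{n/3}\ge e^{h'nT/3}\quad\mbox{for all}\quad n\ge1. \]
Because $P$ is nondecreasing and $h'<h_{\rm top}$ was arbitrary, the theorem follows. \epf

\end{document}
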